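\documentclass[11pt,twoside]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\allowdisplaybreaks

\newcommand{\rr}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\ez}{\epsilon}
\newcommand{\lz}{\lambda}
\newcommand{\dz}{\delta}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Problem}
\newtheorem{Assumption}{Assumption}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Regularity of absolute minimizers for Hamiltonians $H(x,p)$
with rough coefficients and a sharp $C^1$ criterion in the plane
\footnotetext{2020 {\it Mathematics Subject Classification:} Primary 49N60 $\cdot$ 35B65; Secondary 35J70 $\cdot$ 49J52.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
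\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
\noindent{\bf Abstract.}\quad
We study absolute minimizers for $H(x,p)=\langle A(x)p,p\rangle^{1/2}$, where $A$ is uniformly elliptic and has modulus of continuity $\omega$.
In the plane we prove that all such minimizers are $C^1$ if and only if $\int_0^1\sqrt{\omega(r)}\,dr/r<\infty$.
In every dimension we prove that they are $C^{1,\gamma}$ when $A$ is H\"older continuous; for $n\ge3$ this uses a recent $C^{1,\alpha}$ estimate for $\infty$-harmonic functions.
The $C^1$ regularity had been left open even for $A\in C^{1,1}$.
The proofs replace Aronsson's equation by the intrinsic distance and the Rademacher type theorem of Liu and Zhou.
As a result, they also give differentiability at a single point when $H$ is only measurable elsewhere.
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Let $n\ge2$, let $\Omega$ be a domain in $\rn$, and write $B_r=B(0,r)$.
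Following Aronsson \cite{a67}, a function $u\in W^{1,\infty}_\loc(\Omega)$ is an {\it absolute minimizer} for a Hamiltonian $H(x,p)$ if
$$\|H(\cdot,Du)\|_{L^\infty(V)}\le \|H(\cdot,Dv)\|_{L^\infty(V)}$$
for all domains $V\Subset\Omega$ and all $v\in W^{1,\infty}(V)\cap C(\overline V)$ with $v=u$ on $\partial V$.
For $H(x,p)=|p|$ these are the $\infty$-harmonic functions \cite{j93}.
Savin \cite{s05} proved that they are $C^1$ in the plane, and Evans--Smart \cite{es11} that they are everywhere differentiable in all dimensions.
The following estimate is due to Evans--Savin \cite{es08} for $n=2$. For $n\ge3$ it is the main result of the recent preprint \cite{oai}.

\begin{thm}\label{model}
There are $\alpha\in(0,1)$ and $C>0$, depending only on $n$, such that every bounded $\infty$-harmonic function $h$ in $B_1$ satisfies
$\|Dh\|_{C^{0,\alpha}(B_{1/2})}\le C\osc_{B_1}h$.
\end{thm}

Much less is known when $H$ depends on $x$. The basic example is
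\begin{equation}\label{quad}
H(x,p)=\langle A(x)p,p\rangle^{1/2},\quad\mbox{$A$ symmetric and uniformly elliptic,}
\end{equation}
which describes optimal Lipschitz extensions for a Riemannian metric.
Siljander--Wang--Zhou \cite{swz} proved everywhere differentiability when $A\in C^{1,1}$.
Whether absolute minimizers are then $C^1$ is recorded as an open problem by Miao--Wang--Zhou \cite[Section 1]{mwz}.
In this paper we answer this question for much rougher coefficients, and in the plane we find exactly how rough they may be.
We work in the following setting.

\begin{Assumption}
The function $H:\Omega\times\rn\to[0,\infty)$ is measurable, and
\begin{enumerate}
\item[(H1)] $H(x,\cdot)$ is a norm for each $x\in\Omega$;
\item[(H2)] there is $\Lambda\ge1$ with $\Lambda^{-1}|p|\le H(x,p)\le\Lambda|p|$ for all $x$ and $p$.
\end{enumerate}
\end{Assumption}

A {\it modulus} is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(0)=0$.
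We call $H$ {\it $\omega$-Riemannian at $x_0\in\Omega$} if there is an invertible matrix $M$ such that
\begin{equation}\label{riem}
e^{-\omega(|x-x_0|)}|Mp|\le H(x,p)\le e^{\omega(|x-x_0|)}|Mp|\quad\mbox{for almost all $x\in\Omega$ and all $p\in\rn$.}
\end{equation}
If $H$ is given by \eqref{quad} and $A$ has modulus $\omega$, that is, $\|A(x)-A(y)\|\le\omega(|x-y|)$, then $H$ is $\Lambda^2\omega$-Riemannian at every point $x_0$, with $M=A(x_0)^{1/2}$.

Our first result holds in all dimensions. Put $\theta=\alpha/(4+4\alpha)$, with $\alpha$ from Theorem \ref{model}.

\begin{thm}\label{alldim}
Suppose that $H$ satisfies (H1)--(H2), that $u$ is an absolute minimizer for $H$, and that $\omega$ is a modulus with $\int_0^1\omega(r)^\theta\,dr/r<\infty$.
\begin{enumerate}
\item[(i)] If $H$ is $\omega$-Riemannian at $x_0$, then $u$ is differentiable at $x_0$.
\item[(ii)] If $H$ is $\omega$-Riemannian at every point, then $u\in C^1(\Omega)$.
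\item[(iii)] If in (ii) $\omega(r)=Lr^\sigma$ with $0<\sigma\le1$, then for all domains $V\Subset V'\Subset\Omega$,
$$\|Du\|_{C^{0,\theta\sigma/2}(V)}\le C(n,\Lambda,L,\sigma,V,V')\osc_{V'}u.$$
\end{enumerate}
\end{thm}

The exponent $\theta$ is small and not explicit. In the plane a different argument gives the exponent $1/2$.

\begin{thm}\label{plane}
If $n=2$, then (i) and (ii) of Theorem \ref{alldim} hold for every modulus $\omega$ with
\begin{equation}\label{dini}
\int_0^1\frac{\sqrt{\omega(r)}}r\,dr<\infty .
\end{equation}
\end{thm}

Condition \eqref{dini} cannot be weakened in any dimension, even for scalar coefficients.

\begin{thm}\label{sharp}
Let $n\ge2$ and let $\omega\not\equiv0$ be a modulus.
There are a function $a:\rn\to[1/2,2]$ with modulus $\omega$ and an absolute minimizer $u$ for $\sqrt{a(x)}\,|p|$ in $\rn$ such that the following hold.
\begin{enumerate}
\item[(i)] If \eqref{dini} fails, then $u$ is not differentiable at $0$.
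\item[(ii)] If $\omega(r)=r^\sigma$ with $0<\sigma\le1$, then $u$ is not $C^{1,\gamma}$ near $0$ for any $\gamma>\sigma/2$.
\end{enumerate}
\end{thm}

Theorems \ref{plane} and \ref{sharp} combine into the following criterion.

\begin{cor}\label{iff}
Let $n=2$ and let $\omega$ be a modulus. The following are equivalent:
\begin{enumerate}
\item[(i)] for every $A$ with modulus $\omega$, all absolute minimizers for \eqref{quad} are $C^1$;
\item[(ii)] for every $A$ with modulus $\omega$, all absolute minimizers for \eqref{quad} are everywhere differentiable;
\item[(iii)] $\omega$ satisfies \eqref{dini}.
\end{enumerate}
\end{cor}

We compare these results with the literature in two remarks.

\begin{rem}\rm
\begin{enumerate}
\item[(i)] For continuous $A$, Koskela--Shanmugalingam--Zhou \cite{ksz} proved that blow-ups of absolute minimizers are linear. They also gave a matrix field $A$ with an absolute minimizer that is not $C^1$.
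By Theorem \ref{sharp}, blow-ups need not be unique even if $A$ is Dini continuous.
For $\omega(r)\approx|\log r|^{-\beta}$ near $0$, the planar threshold is $\beta>2$.
\item[(ii)] To our knowledge, the strongest earlier differentiability result for \eqref{quad} is that of \cite{swz}. It rests on Aronsson's equation, which contains derivatives of $A$.
Theorem \ref{alldim} weakens its hypothesis from $C^{1,1}$ to $C^{0,\sigma}$ and improves its conclusion to $C^{1,\gamma}$.
\item[(iii)] The planar $C^1$ theorems of Wang--Yu \cite{wy} and Peng--Wang--Zhou \cite{pwz} treat convex Hamiltonians $H(p)$ without $x$-dependence.
\item[(iv)] A related loss of regularity occurs for geodesics of H\"older continuous metrics; see Lytchak--Yaman \cite{ly}.
\end{enumerate}
\end{rem}

\begin{rem}\rm
The preprint \cite{oai} is used only through the statement of Theorem \ref{model}, and only for Theorem \ref{alldim} with $n\ge3$. All other results here are independent of it.
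\end{rem}

The paper is arranged as follows; we indicate the main ideas and their origins along the way.

In Section 2 we pass to the intrinsic distance. Our starting point is the idea of Liu--Zhou \cite{lz}: define this distance by duality, so that an almost everywhere bound on $H(x,Du)$ is equivalent to a Lipschitz bound, with no continuity in $x$.
They use it to prove existence. We use it because a pinching of $H$ such as \eqref{riem} passes directly to a distance defined by duality.
All that we need about $u$ is then contained in Lemmas \ref{cone} and \ref{slope}. These are metric versions of the comparison with cones and the increasing slope estimate of Crandall--Evans--Gariepy \cite{ceg}; see also \cite{cp,ksz,gxy}.

In Section 3 we prove Theorem \ref{alldim}.
A pinching of size $\dz$ moves an absolute minimizer by at most $C\dz^{1/4}$ (Proposition \ref{stab}).
The proof adapts the finite difference argument of Le Gruyer--Archer \cite{lga} and Armstrong--Smart \cite{as}, with a treatment of small slopes in the spirit of \cite{j93,pssw}; compare also \cite{bcr}.
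The usual iteration of Caffarelli \cite{c89} is not available, because one cannot subtract an affine function from $u$. The power rate lets us do without it: each scale is reached in one step from a larger one.

In Section 4 we prove Theorem \ref{plane} by improving flatness in rectangles of eccentricity $\ez$, under a pinching of size $\ez^2$. This is the source of the square root in \eqref{dini}.
The rescaling is that of Evans--Savin \cite{es08}, and the use of planar topology goes back to \cite{s05}.
The main new step is a lower bound for the slope (Lemma \ref{harnack}), which uses no equation.
Curves of steep ascent form a compact lattice, much like the admissible functions in \cite{lz}. A point of small slope therefore lies between two extremal curves. We show that one of them is convex and the other concave, and this contradicts flatness.

In Section 5 we construct the examples of Theorem \ref{sharp}. Section 6 states what remains open.

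\section{Preliminaries}

From now on $H$ satisfies (H1)--(H2). For a ball $B\Subset\Omega$, define
\begin{equation}\label{dist}
d_B(x,y):=\sup\{v(y)-v(x)\ |\ v\in W^{1,\infty}(B),\ \|H(\cdot,Dv)\|_{L^\infty(B)}\le1\}\quad\forall x,y\in B.
\end{equation}
We write $d=d_B$ when $B$ is fixed. The following is the special case of \cite[Theorem 1.3 and Proposition 4.1]{lz} that we need.

\begin{thm}\label{rad}
Let $B\Subset\Omega$ be a ball and let $\lz\ge0$.
\begin{enumerate}
\item[(i)] A function $v:B\to\rr$ is $\lz$-Lipschitz for $d_B$ if and only if $v\in W^{1,\infty}(B)$ and $H(\cdot,Dv)\le\lz$ almost everywhere in $B$.
\item[(ii)] $d_B(x,y)$ is the infimum of the $d_B$-lengths of the curves in $B$ from $x$ to $y$.
\end{enumerate}
\end{thm}

We call $H$ {\it $\dz$-pinched in $B$} if $e^{-\dz}|p|\le H(x,p)\le e^\dz|p|$ for almost all $x\in B$ and all $p$.
By (H2) this always holds with $\dz=\log\Lambda$. If $H$ is $\dz$-pinched in $B$, then
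\begin{equation}\label{bilip}
e^{-\dz}|x-y|\le d_B(x,y)\le e^\dz|x-y|\quad\forall x,y\in B.
\end{equation}
Indeed, linear test functions in \eqref{dist} give the first inequality, and every test function satisfies $|Dv|\le e^\dz$.

\begin{lem}\label{local}
Let $V\subset B$ be open, $v\in W^{1,\infty}_\loc(V)$ and $\lz\ge0$.
Then $H(\cdot,Dv)\le\lz$ almost everywhere in $V$ if and only if $v$ is locally $\lz$-Lipschitz for $d_B$ in $V$.
\end{lem}

\begin{proof}
On a ball $B'\subset V$ we have $d_B\le d_{B'}$. So the ``if'' part follows from Theorem \ref{rad}(i) in small balls $B'$.
For the converse we may assume $\lz>0$. Fix $x\in V$ and put $\psi=\lz(r-d_B(x,\cdot))^+$, with $r>0$ so small that $\psi$ has compact support in $V$.
The function $\max\{\min\{v-v(x),\psi\},-\psi\}$, extended by zero, satisfies $H\le\lz$ almost everywhere in $B$.
Hence it is $\lz$-Lipschitz for $d_B$, and it equals $v-v(x)$ near $x$.
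\end{proof}

In the next two lemmas $u$ is an absolute minimizer for $H$ in $\Omega$. Note that $-u$ is one too.

\begin{lem}\label{cone}
Let $V\Subset B$ be open, $z\in B\setminus V$, $\lz\ge0$ and $c\in\rr$.
If $u\le c+\lz d(z,\cdot)$ on $\partial V$, then the same holds in $V$.
\end{lem}

\begin{proof}
Put $v=c+\lz d(z,\cdot)$, and suppose that $W$ is a component of $\{x\in V\,|\,u(x)>v(x)\}$. Then $u=v$ on $\partial W$.
By Theorem \ref{rad}(i) and minimality, $H(\cdot,Du)\le\lz$ almost everywhere in $W$.
Take $x\in W$ and a curve from $z$ to $x$ of $d$-length $\ell$. Let $y\in\partial W$ be its last point outside $W$.
By Lemma \ref{local}, $u(x)-u(y)$ is at most $\lz$ times the length of the part after $y$. Since $u(y)=v(y)$, we get $u(x)\le c+\lz\ell$.
Theorem \ref{rad}(ii) now gives $u(x)\le v(x)$, a contradiction.
\end{proof}

Define the {\it slope} of $u$ by
$$S(x):=\lim_{r\to0}\|H(\cdot,Du)\|_{L^\infty(B(x,r))}.$$
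It is upper semicontinuous, and $H(\cdot,Du)\le S$ almost everywhere.

\begin{lem}\label{slope}
Suppose that $H$ is $\dz$-pinched in $B$.
\begin{enumerate}
\item[(i)] For $x,y\in B$ we have $|u(y)-u(x)|\le e^\dz|y-x|\max_{[x,y]}S$.
\item[(ii)] Let $V\Subset B$ be open, $x\in V$ and $S(x)\ge\lz>0$. Then there are $x^\pm\in\partial V$ with
$$S(x^\pm)\ge\lz\quad\mbox{and}\quad\pm[u(x^\pm)-u(x)]\ge e^{-\dz}\lz|x^\pm-x|.$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) For each $\ez>0$ we have $|Du|\le e^\dz(\max_{[x,y]}S+\ez)$ almost everywhere near the segment $[x,y]$. This gives (i).

(ii) It is enough to find $x^+$. Fix $r>0$ so small that $D_z=\{d(z,\cdot)<r\}\Subset B$ for all $z\in\overline V$.
We claim that for each $z\in V$ there is $y$ with
\begin{equation}\label{step}
d(z,y)=r,\qquad u(y)-u(z)\ge S(z)r,\qquad S(y)\ge S(z).
\end{equation}
For $z'\in D_z$ put $m(z')=\max_{y\in\partial D_z}[u(y)-u(z')]/d(z',y)$.
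This function is continuous, and it is nonnegative by Lemma \ref{cone} with $\lz=0$.
Lemma \ref{cone} in $D_z\setminus\{z'\}$ gives
\begin{equation}\label{upcone}
u\le u(z')+m(z')d(z',\cdot)\quad\mbox{in } D_z.
\end{equation}
Using this for all $z'$ near $z$, together with Lemma \ref{local}, we get $S(z)\le m:=m(z)$.

Let $y\in\partial D_z$ attain $m$, and suppose that $S(y)<m'<m$.
By Lemma \ref{local}, $u$ is $m'$-Lipschitz on $\{d(y,\cdot)\le\rho\}$ for some $\rho\in(0,r)$.
For $0<\ez<\rho$, Theorem \ref{rad}(ii) provides $y'$ with $d(y',y)=\rho$ and $d(z,y')\le r+\ez-\rho$.
By \eqref{upcone},
$$mr=u(y)-u(z)\le m'\rho+m(r+\ez-\rho),$$
which fails for small $\ez$. So $S(y)\ge m$, and \eqref{step} follows.

Now iterate \eqref{step}, starting from $x$. Each step raises $u$ by at least $\lz r$, so the chain leaves $V$.
Its first point $y_r\notin V$ satisfies $S(y_r)\ge\lz$ and $u(y_r)-u(x)\ge\lz d(x,y_r)$.
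By \eqref{bilip} and the upper semicontinuity of $S$, any limit point of $y_r$ as $r\to0$ serves as $x^+$.
\end{proof}

Applying (ii) to balls $V$, we obtain the Lipschitz estimate
\begin{equation}\label{lip}
\|Du\|_{L^\infty(B(x,r/2))}\le\frac{2e^{2\dz}}r\osc_{B(x,r)}u\quad\mbox{whenever $B(x,r)\subset B$.}
\end{equation}

We end this section with a reduction. Call $u$ {\it $\omega$-normalized} if $u$ is an absolute minimizer for some $H$ in a domain containing $\overline B_2$, and
$$u(0)=0,\qquad\|Du\|_{L^\infty(B_2)}\le1,\qquad\mbox{$H$ is $\omega(r)$-pinched in $B_r$ for $0<r\le2$.}$$

\begin{lem}\label{reduce}
Let $\omega$ be a modulus, and let $\Xi$ be nondecreasing with $\Xi(0+)=0$. Suppose that every $\omega$-normalized $u$ is differentiable at $0$ and satisfies
\begin{equation}\label{taylor}
|u(x)-Du(0)\cdot x|\le s\,\Xi(s)\quad\forall x\in B_s,\ 0<s\le1.
\end{equation}
Then (i) and (ii) of Theorem \ref{alldim} hold for $\omega$. In case (ii), for $V\Subset V'\Subset\Omega$ there is $C=C(\Lambda,V,V')$ such that
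$$|Du(x)-Du(x')|\le C\,\Xi(C|x-x'|)\osc_{V'}u\quad\mbox{for $x,x'\in V$ with $C|x-x'|\le1$.}$$
\end{lem}

\begin{proof}
Assume \eqref{riem}. By (H2), $\|M\|,\|M^{-1}\|\le\Lambda$. Take $r_0\le1$ with $B(x_0,r_0)\Subset\Omega$, and put
$$\Phi(\xi)=x_0+\frac{r_0}{8\Lambda}M^{T}\xi,\qquad\widetilde H(\xi,p)=H(\Phi(\xi),M^{-1}p).$$
Then $u\circ\Phi-u(x_0)$ is an absolute minimizer for $\widetilde H$.
By \eqref{lip}, it is $\omega$-normalized after division by $C(\Lambda)\osc_{B(x_0,r_0)}u$. This proves (i).

In case (ii) we obtain an expansion of the form \eqref{taylor} at all points of $V$, with uniform constants.
Comparing the expansions at $x$ and at $x'$ on $B(x,|x-x'|)$ gives the last assertion.
\end{proof}

\section{Proof of Theorem \ref{alldim}}

We begin with a quantitative stability estimate.

\begin{prop}\label{stab}
Let $u$ be an absolute minimizer for $H$ in $\Omega\supset\overline B_2$, with $\|Du\|_{L^\infty(B_2)}\le1$. Suppose that $H$ is $\dz$-pinched in $B_2$, where $\dz>0$.
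Let $h$ be the $\infty$-harmonic function in $B_1$ with $h=u$ on $\partial B_1$. Then
$$|u-h|\le10(64\dz)^{1/4}\quad\mbox{in } B_1.$$
\end{prop}

\begin{proof}
The function $h$ exists and is $1$-Lipschitz on $\overline B_1$; see \cite{j93,acj}.
Put $\tau=(64\dz)^{1/4}$. Since $|u-h|\le2$, we may assume $\tau<1/4$.
We may also assume $0\le u\le2$ on $\overline B_1$, and by symmetry we only bound $u-h$ from above.
On $\overline B_{1-\tau}$ define
$$U(x)=\max_{\overline B(x,\tau)}u,\qquad G(x)=\min_{\overline B(x,\tau)}h,\qquad W=U+\frac\tau2U^2.$$
For $f\in C(\overline B_{1-\tau})$ and $x\in B_{1-2\tau}$, write
$$D^+f(x)=\max_{\overline B(x,\tau)}f-f(x),\qquad D^-f(x)=f(x)-\min_{\overline B(x,\tau)}f.$$

{\bf Step 1.} We show that in $B_{1-2\tau}$,
\begin{equation}\label{fd}
D^+G\le D^-G,\qquad\mbox{and}\qquad D^+W\ge D^-W\ \mbox{ wherever }\ D^-W\ge\tau^2.
\end{equation}
Fix $x$, and put $a=D^+U(x)$ and $b=U(x)-u(x)$. Then $D^-U(x)\le b\le\tau$, and $u\le u(x)+a+b$ on $\overline B(x,2\tau)$.
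Lemma \ref{cone} in $B(x,2\tau)\setminus\{x\}$ and \eqref{bilip} give $b\le\frac12e^{2\dz}(a+b)$. Hence
$$a\ge(1-4\dz)b\ge D^-U(x)-4\dz\tau.$$
The same argument for $-h$, with $\dz=0$, gives the first inequality in \eqref{fd}.

Next put $b'=D^-U(x)$ and $\kappa=1+\tau U(x)\in[1,2]$. Then
$$D^+W(x)=\kappa a+\tfrac\tau2a^2,\qquad D^-W(x)=\kappa b'-\tfrac\tau2b'^2.$$
If $D^-W(x)\ge\tau^2$, then $b'\ge\tau^2/2$, and so $D^+W(x)-D^-W(x)\ge\tau^5/8-8\dz\tau=0$.

\medskip
{\bf Step 2.} Let $N=\overline B_{1-\tau}\setminus B_{1-2\tau}$, and let $\Sigma$ be the set of points of $B_{1-2\tau}$ where $\max\{D^+W,D^-G\}\ge\tau^2$.
The set $\Sigma\cup N$ is compact. We show that the maximum of $W-G$ over it is attained in $N$.
Among the maximum points choose $x$ with $W(x)$ largest, and suppose that $x\in\Sigma$.

{\it Case 1: $D^+W(x)\ge D^-G(x)$.} Then $D^+W(x)\ge\tau^2$. Take $y\in\overline B(x,\tau)$ with $W(y)=W(x)+D^+W(x)$.
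If $y\notin N$, then $D^-W(y)\ge\tau^2$, and so $y\in\Sigma$ by \eqref{fd}.
Moreover $G(y)-G(x)\le D^+G(x)\le D^+W(x)$. Thus $y$ is a maximum point with $W(y)>W(x)$, a contradiction.

{\it Case 2: $D^-G(x)>D^+W(x)$.} Then $D^-G(x)\ge\tau^2$, and \eqref{fd} gives $D^-W(x)<D^-G(x)$.
Take $y\in\overline B(x,\tau)$ with $G(y)=G(x)-D^-G(x)$.
If $y\notin N$, then $D^-G(y)\ge D^+G(y)\ge\tau^2$, and so $y\in\Sigma$.
Now $(W-G)(y)>(W-G)(x)$, again a contradiction.

\medskip
{\bf Step 3.} At points of $B_{1-2\tau}\setminus\Sigma$, \eqref{fd} gives $D^-W<\tau^2$ and $D^+G<\tau^2$.
From such a point, move radially outwards in steps of length $\tau$ until $\Sigma\cup N$ is reached.
There are at most $1/\tau$ steps, and each lowers $W-G$ by at most $2\tau^2$.
On $N$ we have $W-G\le u-h+4\tau\le8\tau$. Therefore $u-h\le W-G\le10\tau$ on $\overline B_{1-\tau}$.
In the rest of $B_1$ we have $u-h\le2\tau$.
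\end{proof}

The next lemma requires no integrability of $\omega$. It will also be used in Section 4.

\begin{lem}\label{flat}
There is $C_0=C_0(n)$ with the following property. Put
$$\beta(s)=C_0[\omega(2\sqrt s)+s]^\theta.$$
If $u$ is $\omega$-normalized and $0<s\le1$, then there is $q_s\in\rn$ with $|q_s|\le1$ and
$$|u(x)-q_s\cdot x|\le s\beta(s)\quad\forall x\in B_s.$$
\end{lem}

\begin{proof}
Put $\dz=\omega(2\sqrt s)+s$ and $\rho=\dz^{1/(4+4\alpha)}$, so that $\rho^\alpha=\dz^\theta$.
If $\rho>1/2$, take $q_s=0$. Otherwise put $r=s/\rho$. Since $\rho\ge\sqrt s$, we have $r\le\sqrt s$.
Thus Proposition \ref{stab} applies to $u_r(x)=u(rx)/r$ with this $\dz$.
Let $h$ be the resulting $\infty$-harmonic function and $q_s=Dh(0)$. By Theorem \ref{model},
$$|u_r(x)-q_s\cdot x|\le C\dz^{1/4}+C\rho^{1+\alpha}=2C\rho^{1+\alpha}\quad\forall x\in B_\rho.$$
Scaling back proves the lemma.
\end{proof}

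\begin{proof}[Proof of Theorem \ref{alldim}]
Let $u$ be $\omega$-normalized. Since $\beta$ is nondecreasing, Lemma \ref{flat} gives $|q_s-q_{s'}|\le3\beta(s)$ for $s/2\le s'\le s$.
The assumption on $\omega$ implies $\int_0^1\beta(t)\,dt/t<\infty$.
Hence $q_s$ converges as $s\to0$, the function $u$ is differentiable at $0$, and \eqref{taylor} holds with
$$\Xi(s)=C\int_0^{2s}\beta(t)\,\frac{dt}t.$$
If $\omega(r)=Lr^\sigma$, then $\Xi(s)\le Cs^{\theta\sigma/2}$ for $s\le1$. The theorem follows from Lemma \ref{reduce} and \eqref{lip}.
\end{proof}

\section{Proof of Theorem \ref{plane}}

In this section $n=2$. Let $q\ne0$, $e=q/|q|$, $r>0$ and $0<\ez<1$. We say that $u$ is {\it $(q,r,\ez)$-flat} if
$$|u(x)-q\cdot x|\le|q|\ez^2r\quad\mbox{on}\quad Q(q,r,\ez):=\{x\ |\ |x\cdot e|\le r,\ |x\cdot e^\perp|\le\ez r\}.$$
Theorem \ref{plane} rests on the following improvement of flatness.

\begin{prop}\label{improve}
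There is an absolute constant $\eta\in(0,1/2)$ with the following property.
Let $u$ be a $(q,r,\ez)$-flat absolute minimizer for $H$ in $\Omega\supset\overline B_{2r}$, with $u(0)=0$.
Suppose that $\ez\le\eta$ and that $H$ is $\eta\ez^2$-pinched in $B_{2r}$. Then there are $q'\ne0$ and $r'$ with
$$|q'-q|\le\eta^{-1}\ez|q|,\qquad\eta r\le r'\le r/2,$$
such that $u$ is $(q',r',\ez')$-flat for all $\ez'\in[\ez/2,\ez]$.
\end{prop}

We argue by contradiction. Suppose that for each $\eta=1/k$ there is a counterexample $u_k$, with Hamiltonian $H_k$, slope $S_k$ and parameter $\ez_k\le1/k$.
After a rotation, a dilation and multiplication by a constant, we may assume that $q=(1,0)$ and $r=1$.
Then $H_k$ is $\dz_k$-pinched in $B_2$, where $\dz_k=\ez_k^2/k$.

We write points of $[-1,1]^2$ as $P=(t,y)$ and $P'=(t',y')$, and call the first coordinate time. Put $X_k(P)=(t,\ez_ky)$ and
$$w_k(P)=\frac{u_k(X_k(P))-t}{\ez_k^2},\qquad\mu_k(P)=\frac{S_k(X_k(P))-1}{\ez_k^2}.$$
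Then $|w_k|\le1$, $w_k(0)=0$, and $\mu_k$ is upper semicontinuous. The Euclidean distance turns into
$$c_k(P,P')=\frac{|X_k(P')-X_k(P)|-(t'-t)}{\ez_k^2}\ge0.$$
Let $P_k\to P$ and $P_k'\to P'\ne P$. If $t'\le t$, then $c_k(P_k,P_k')\to\infty$. If $t'>t$, then
$$c_k(P_k,P_k')\to c(P,P'):=\frac{(y'-y)^2}{2(t'-t)}.$$
For three points with increasing times,
\begin{equation}\label{tri}
c(P,P'')\le c(P,P')+c(P',P''),\quad\mbox{with equality exactly when $P'\in[P,P'']$.}
\end{equation}

Fix the constants and the rectangle
$$T=10^{-6},\qquad K=700/T,\qquad R=[-T,T]\times[-\tfrac38,\tfrac38].$$
We will often meet the inequality
\begin{equation}\label{steep}
a'-a\ge c(P,P')+\lz(t'-t),
\end{equation}
with $|a|,|a'|\le1$, $0<t'-t\le2T$ and $\lz\ge-K$. It implies
\begin{equation}\label{displ}
|y'-y|^2\le2(t'-t)\big(2+2T\max\{-\lz,0\}\big)\le2804(t'-t),\quad\mbox{and so}\quad|y'-y|<\tfrac18.
\end{equation}

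The first lemma is Lemma \ref{slope} in the new variables.

\begin{lem}\label{resc}
The following hold, also along any subsequence.
\begin{enumerate}
\item[(i)] Let $P_k\to P$ and $P_k'\to P'$ with $t<t'$. If $\limsup_k\max_{[P_k,P_k']}\mu_k\le\lz\in\rr$, then
$$\limsup_{k\to\infty}[w_k(P_k')-w_k(P_k)]\le c(P,P')+\lz(t'-t).$$
\item[(ii)] For large $k$, $\mu_k\le9$ on $[-\frac12,\frac12]^2$.
\item[(iii)] Let $P_k\to P\in R$, $w_k(P_k)\to a$, and $\mu_k(P_k)\ge\lz_k$, where $\lz_k\to\lz\ge-K$. Let $0<t'-t\le2T$.
Then, along a subsequence, there are points $P_k'\to P'$ of time $t'$ such that $\mu_k(P_k')\ge\lz_k$, $w_k(P_k')\to a'$, and \eqref{steep} holds.
If $0<t-t'\le2T$, the same is true with $(P,a)$ and $(P',a')$ exchanged in \eqref{steep}.
\end{enumerate}
\end{lem}

\begin{proof}
(i) This is Lemma \ref{slope}(i), since $\dz_k/\ez_k^2\to0$.

(ii) Let $x\in X_k([-\frac12,\frac12]^2)$ with $S_k(x)>0$. Apply Lemma \ref{slope}(ii) with $V=X_k((-1,1)^2)$, and put $z=x^+-x$. By flatness,
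$$e^{-\dz_k}S_k(x)|z|\le z_1+2\ez_k^2.$$
Put $m=1+8\ez_k^2$. We claim that the right side is at most $m|z|$.
This is clear if $|z_1|\ge1/2$. Otherwise $|z_2|\ge\ez_k/2$, and the Cauchy--Schwarz inequality gives
$m|z|\ge z_1+\sqrt{m^2-1}\,|z_2|\ge z_1+2\ez_k^2$.
Hence $S_k(x)\le e^{\dz_k}m$, which proves (ii).

(iii) Let $t'>t$. Apply Lemma \ref{slope}(ii) with $V=X_k(V_0)$, where $V_0=(-1,t')\times(-1,1)$.
We get $P_k'\in\partial V_0$ with $\mu_k(P_k')\ge\lz_k$ and
$$w_k(P_k')-w_k(P_k)\ge c_k(P_k,P_k')+(\lz+o(1))|X_k(P_k')-X_k(P_k)|.$$
In particular $c_k(P_k,P_k')$ is bounded. So every limit point of $P'_k$ is later than $P$, and it satisfies \eqref{steep} with its own time in place of $t'$.
By \eqref{displ} it lies in the interior of the side $\{t'\}\times[-1,1]$. Therefore $P_k'$ lies on this side for large $k$.
For $t'<t$, use $x^-$ and $V_0=(t',1)\times(-1,1)$.
\end{proof}

Applying (i) to a horizontal segment and using $|w_k|\le1$, we find
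\begin{equation}\label{fast}
\liminf_{k\to\infty}\ \max_{[-T,T]\times\{y_0\}}\mu_k\ge-\frac1T\quad\forall y_0\in[-\tfrac38,\tfrac38].
\end{equation}

We do not know that the $w_k$ are equicontinuous. We therefore pass to the limit only on the set where the slope is not too small.

\begin{lem}\label{limit}
After passing to a subsequence, there are a compact set $F\subset R$, a continuous function $w:F\to[-1,1]$, and an upper semicontinuous function $\mu:R\to[-K,9]$, equal to $-K$ outside $F$, with the following properties.
\begin{enumerate}
\item[(i)] For compact $E\subset R$ we have $\limsup_k\max_E\mu_k\le\max_E\mu$.
Each $P\in F$ is the limit of points $P_k\in R$ with $w_k(P_k)\to w(P)$.
\item[(ii)] If $P,P'\in F$, $t<t'$, and the open segment between $P$ and $P'$ misses $F$, then
$$w(P')-w(P)\le c(P,P')-K(t'-t).$$
\item[(iii)] Let $\lz\ge-K$. Call a continuous function $g$ on $[-T,T]$ $\lz$-steep if its graph lies in $F$, and any two points $P,P'$ of the graph with $t<t'$ satisfy \eqref{steep} with $a=w(P)$ and $a'=w(P')$.
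Then every $P\in F$ with $|y|\le1/4$ and $\mu(P)\ge\lz$ lies on the graph of a $\lz$-steep function.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{resc}(ii) and \eqref{fast}, for large $k$ the sets
$$\Gamma_k=\{(P,w_k(P),\lz)\ |\ P\in R,\ -K\le\lz\le\mu_k(P)\}$$
are nonempty, compact and uniformly bounded. Along a subsequence they converge in the Hausdorff distance to a compact set $\Gamma$.
Let $F$ be the projection of $\Gamma$ to $R$. For $P\in F$, let $\mu(P)$ be the largest $\lz$ that occurs over $P$.

Suppose that $(P,a,\lz)$ and $(P,\widetilde a,\widetilde\lz)$ both belong to $\Gamma$, and let $\tau>0$ be small.
Lemma \ref{resc}(iii) gives points converging to some $P_\tau$ of time $t-\tau$, at which $w_k$ tends to a number $a_\tau$ with
$$a-a_\tau\ge c(P_\tau,P)-K\tau.$$
By \eqref{displ} and Lemma \ref{resc}(i)--(ii), we also have $\widetilde a-a_\tau\le c(P_\tau,P)+9\tau$.
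Letting $\tau\to0$ gives $\widetilde a\le a$. By symmetry $\widetilde a=a$, and we call this number $w(P)$.
The graph of $w$ is compact, so $w$ is continuous. The upper semicontinuity of $\mu$ and property (i) follow from the Hausdorff convergence.

For (ii), cut the segment into two end pieces of duration $\tau$ and a middle piece.
Apply Lemma \ref{resc}(i) with $\lz=9$ to the end pieces, and with $\lz=-K$ to the middle piece. Add the three inequalities, use the equality case of \eqref{tri}, and let $\tau\to0$.

For (iii), take a partition of $[-T,T]$ that contains the time of $P$.
Starting at $P$, apply Lemma \ref{resc}(iii) successively, forwards and backwards along the partition.
By \eqref{tri}, any two points obtained satisfy \eqref{steep}.
By \eqref{displ} they stay in $\{|y|<3/8\}$. So they lie in $F$ and have $\mu\ge\lz$, and the construction continues.
By \eqref{displ} again, the piecewise linear interpolants are uniformly H\"older continuous.
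As the mesh tends to $0$, a subsequence converges to a $\lz$-steep function.
\end{proof}

The next lemma is the lower bound for the slope.

\begin{lem}\label{harnack}
The origin belongs to $F$.
\end{lem}

\begin{proof}
Suppose not. Let $\mathcal G$ be the set of $(-K)$-steep functions, and let $\mathcal G_\pm=\{g\in\mathcal G\,|\,\pm g(0)>0\}$.
Then $\mathcal G=\mathcal G_+\cup\mathcal G_-$, and by \eqref{displ} both $\mathcal G_\pm$ are compact in $C([-T,T])$.

\medskip
{\bf Step 1. Extremal curves.}
By \eqref{fast} and Lemma \ref{limit}(i), the segment $[-T,T]\times\{5\sqrt T\}$ contains a point where $\mu\ge-1/T$. This point lies in $F$, so a $(-1/T)$-steep function $g$ passes through it.
By \eqref{displ} the oscillation of $g$ is at most $4\sqrt T$. Hence $g\in\mathcal G_+$ and $g\le9\sqrt T$.
Likewise $\mathcal G_-$ contains a function that is at least $-9\sqrt T$.

The set $\mathcal G$ is closed under minima and maxima.
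Indeed, let $P$ and $P'$ lie on the graph of $\min\{g_1,g_2\}$, with $P$ on that of $g_1$ and $P'$ on that of $g_2$.
Then $g_1=g_2$ at some time between $t$ and $t'$, and \eqref{steep} for $P,P'$ follows from \eqref{tri}. Maxima are treated in the same way.

By compactness, $\mathcal G_+$ has a least element $g_+\le9\sqrt T$, and $\mathcal G_-$ has a greatest element $g_-\ge-9\sqrt T$.
Put
$$D=\{(t,y)\ |\ |t|\le T,\ g_-(t)<y<g_+(t)\}.$$
Then $D\cap F=\emptyset$. Otherwise Lemma \ref{limit}(iii) would give $g\in\mathcal G$ whose graph meets $D$, whereas $g\ge g_+$ or $g\le g_-$.

\medskip
{\bf Step 2. Convexity.}
Let $I$ be the component of $\{g_+>g_-\}$ containing $0$. We claim that $g_+$ is convex and $g_-$ is concave on $I$.

It suffices to prove this on subintervals $J$ so short that $\max_Jg_-<\min_Jg_+$.
If $g_+$ is not convex on $J$, there are points $P,P''$ of its graph over $J$ such that the open chord between them lies strictly below the graph.
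This open chord lies in $D$. By Lemma \ref{limit}(ii),
$$w(P'')-w(P)\le c(P,P'')-K(t''-t).$$
On the other hand, take a point $P'$ of the graph between $P$ and $P''$. Steepness and \eqref{tri} give
$$w(P'')-w(P)\ge c(P,P')+c(P',P'')-K(t''-t)>c(P,P'')-K(t''-t).$$
This is a contradiction. The proof for $g_-$ is the same.

\medskip
{\bf Step 3. Conclusion.}
The function $g_+-g_-$ is positive and convex on $I$, so it cannot vanish at both endpoints of $I$.
Hence $I$ contains $[0,T/2]$ or $[-T/2,0]$.
On that interval the concave function $g_-$ and the convex function $g_+$ are strictly separated by an affine function.
Its graph is a segment in $D$ of duration $T/2$, on which $|y|\le9\sqrt T$ and $\mu=-K$.
By Lemma \ref{limit}(i) and Lemma \ref{resc}(i),
$$-2\le\frac{(18\sqrt T)^2}{T}-\frac{KT}2=324-350,$$
which is false.
\end{proof}

We can now approximate $w_k$ by an affine function, trapping it between two cones as in Crandall--Evans \cite{ce}.

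\begin{proof}[Proof of Proposition \ref{improve}]
By Lemma \ref{harnack}, $0\in F$. Put $\lz=\mu(0)$ and $\nu=1/500$. Let $g$ be a $\lz$-steep function with $g(0)=0$.
Choose a closed rectangle $N\subset R$, centred at $0$, on which $\mu\le\lz+\nu^2$. For $\tau>0$ put
$$P^\pm=(\pm\tau,g(\pm\tau)),\qquad b_\pm=\pm g(\pm\tau)/\tau,\qquad\rho=\nu\tau,$$
$$\Pi=\{(t,y)\ |\ |t|\le2\rho,\ |y-b_-t|\le2\rho\}.$$
Fix $\tau$ so small that $P^\pm$ and $\Pi$ lie in the interior of $N$. Steepness gives
\begin{equation}\label{two}
w(P^+)-w(0)\ge(\tfrac12b_+^2+\lz)\tau,\qquad w(0)-w(P^-)\ge(\tfrac12b_-^2+\lz)\tau.
\end{equation}
By Lemma \ref{limit}(i), we may use Lemma \ref{resc}(i) in $N$ with the bound $\lz+\nu^2$. In particular,
$$w(P^+)-w(P^-)\le[\tfrac14(b_++b_-)^2+2\lz+2\nu^2]\tau.$$
Together with \eqref{two}, this yields $|b_+-b_-|\le3\nu$.

Write $L_\pm(t,y)=b_\pm y+(\lz-\frac12b_\pm^2)t$. Let $P_k\to P=(t,y)\in\Pi$, and note that $|t|\le\tau/2$. We have
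$$c(P^-,P)=\frac{(y-b_-t)^2}{2(t+\tau)}+b_-(y-b_-t)+\frac12b_-^2(t+\tau).$$
So Lemma \ref{resc}(i) and \eqref{two} give
$$\limsup_{k\to\infty}w_k(P_k)\le w(0)+L_-(P)+\frac{(y-b_-t)^2}\tau+2\nu^2\tau.$$
Using $P^+$ in the same way,
$$\liminf_{k\to\infty}w_k(P_k)\ge w(0)+L_+(P)-\frac{(y-b_+t)^2}\tau-2\nu^2\tau.$$
On $\Pi$ we have $|y-b_\pm t|\le4\rho$, and
$$|L_+-L_-|=|(b_+-b_-)(y-b_-t)-\tfrac12(b_+-b_-)^2t|\le8\nu\rho.$$
Hence $\limsup_k\max_\Pi|w_k-w(0)-L_-|\le26\nu\rho$. Since $w_k(0)=0$, we conclude that
$$\limsup_{k\to\infty}\max_\Pi|w_k-L_-|\le52\nu\rho<\rho/8.$$

Put $q_k'=\big(1+(\lz-\frac12b_-^2)\ez_k^2,\ b_-\ez_k\big)$. For large $k$ we have $|q_k'|\ge1/2$ and
$$|u_k(x)-q_k'\cdot x|\le\ez_k^2\rho/8\le|q_k'|(\ez_k/2)^2\rho\quad\forall x\in X_k(\Pi).$$
The rectangles $X_k^{-1}(Q(q_k',\rho,\ez_k))$ converge to $\{|t|\le\rho,\ |y-b_-t|\le\rho\}$, so they lie in $\Pi$ for large $k$.
Also $|q_k'-(1,0)|\le k\ez_k$ and $1/k\le\rho\le1/2$ for large $k$.
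Thus $u_k$ satisfies the conclusion with $\eta=1/k$, $q'=q_k'$ and $r'=\rho$. This contradicts the choice of $u_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
We verify the hypothesis of Lemma \ref{reduce}. Let $u$ be $\omega$-normalized, and let $q_s$ and $\beta$ be as in Lemma \ref{flat}. Put
$$\ez(s)=\Big(2\sqrt{\beta(s)}+\frac{\omega(s)}\eta\Big)^{1/2},\qquad
E(s)=2\ez(s)+\frac2{\sqrt\eta}\sum_{k\ge1}\sqrt{\omega(2^{-k}s)}.$$
By \eqref{dini}, $E(s)\to0$ as $s\to0$. We only consider $s$ so small that $E(s)\le\eta$.

\medskip
{\bf Case 1.} $|q_s|\ge\sqrt{\beta(s)}$.
Put $p_0=q_s$, $r_0=s/2$ and $\ez_0=\ez(s)$. By Lemma \ref{flat}, $u$ is $(p_0,r_0,\ez_0)$-flat, and $\omega(2r_0)\le\eta\ez_0^2$.
Apply Proposition \ref{improve} repeatedly, each time choosing
$$\ez_{k+1}=\max\Big\{\frac{\ez_k}2,\ \sqrt{\omega(2r_{k+1})/\eta}\Big\}\in\Big[\frac{\ez_k}2,\ez_k\Big].$$
We obtain that $u$ is $(p_k,r_k,\ez_k)$-flat for all $k$, where
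$$\eta r_k\le r_{k+1}\le r_k/2,\qquad|p_{k+1}-p_k|\le\eta^{-1}\ez_k|p_k|,\qquad\sum_k\ez_k\le E(s).$$
Hence $|p_k|\le3$, and $p_k$ converges to some $p$ with $|p-q_s|\le3E(s)/\eta$.
On the disc about $0$ of radius $s_k=\ez_kr_k$ we have $|u(x)-p_k\cdot x|\le3\ez_ks_k$.
Since $s_k\to0$, $s_{k+1}\ge\eta s_k/2$ and $\ez_k\to0$, the function $u$ is differentiable at $0$, with $Du(0)=p$.

\medskip
{\bf Case 2.} $|q_s|<\sqrt{\beta(s)}$.
Then $\osc_{B_s}u\le4s\sqrt{\beta(s)}$. By \eqref{lip}, $u$ is $C\sqrt{\beta(s)}$-Lipschitz on $B_{s/2}$.

\medskip
If Case 2 occurs for all small $s$, then $u$ is differentiable at $0$ with $Du(0)=0$. So $u$ is always differentiable at $0$.
In both cases $|Du(0)-q_s|\le CE(s)$. By Lemma \ref{flat}, \eqref{taylor} holds with $\Xi(s)=CE(s)$ for small $s$, and it holds trivially with $\Xi(s)\ge2$ for the remaining $s$.
Lemma \ref{reduce} completes the proof.
\end{proof}

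\section{Proof of Theorem \ref{sharp}}

We build a Lipschitz function $u$ whose gradient turns by an angle $\ez_k$ inside each of a sequence of thin nested rectangles, while its length changes only by $O(\ez_k^2)$. We then choose $a$ so that $H(\cdot,Du)=1$.
The construction is planar. For $n\ge3$, all functions are taken independent of the remaining variables.

\begin{proof}[Proof of Theorem \ref{sharp}]
{\bf Step 1. The construction.} Let $c_0>0$ be small. For $k\ge0$ put
$$s_k=16^{-k},\qquad\ez_k=c_0\sqrt{\omega(s_k)},\qquad r_k=s_k/\ez_k.$$
We take $c_0$ so small that $\ez_0\le1/10$. By concavity, $\ez_k/4\le\ez_{k+1}\le\ez_k$, and so $r_{k+1}\le r_k/4$.
Let $e_0=(1,0)$, and let $e_{k+1}$ be $e_k$ rotated counterclockwise by the angle $\ez_k$. Put
$$Q_k=\{x\ |\ |x\cdot e_k|\le r_k,\ |x\cdot e_k^\perp|\le s_k\}.$$
For $x\in Q_{k+1}$ we have
$$|x\cdot e_k|\le r_{k+1}+\ez_ks_{k+1}\le\tfrac5{16}r_k,\qquad|x\cdot e_k^\perp|\le\ez_kr_{k+1}+s_{k+1}\le\tfrac5{16}s_k.$$
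Thus $Q_{k+1}$ lies in the interior of $\frac12Q_k$.

Fix $\chi\in C_c^\infty((-1,1)^2)$ with $\chi=1$ on $[-\frac12,\frac12]^2$. Define $u_0(x)=e_0\cdot x$ and
$$u_{k+1}(x)=u_k(x)+\chi\Big(\frac{x\cdot e_k}{r_k},\frac{x\cdot e_k^\perp}{s_k}\Big)(e_{k+1}-e_k)\cdot x.$$
By induction, $u_k(x)=e_k\cdot x$ near $Q_k$. In the coordinates $t=x\cdot e_k/r_k$ and $y=x\cdot e_k^\perp/s_k$,
$$u_{k+1}-u_k=\ez_ks_k\psi_k(t,y),\qquad\psi_k(t,y)=\chi(t,y)\Big(\frac{\cos\ez_k-1}{\ez_k^2}\,t+\frac{\sin\ez_k}{\ez_k}\,y\Big).$$
The functions $\psi_k$ are bounded in $C^2$ by an absolute constant. Moreover,
$$f_k:=|Du_{k+1}|^2-|Du_k|^2=\ez_k^2\big[2\partial_t\psi_k+(\partial_y\psi_k)^2+\ez_k^2(\partial_t\psi_k)^2\big].$$
The function $f_k$ vanishes outside $Q_k$ and on $\frac12Q_k$, so the $f_k$ have disjoint supports. Also $|f_k|\le C\ez_k^2$ and $|Df_k|\le C\ez_k^2/s_k$.
By the concavity of $\omega$,
$$|f_k(x)-f_k(x')|\le Cc_0^2\,\omega(s_k)\min\{1,|x-x'|/s_k\}\le Cc_0^2\,\omega(|x-x'|).$$
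Put $f=1+\sum_kf_k$ and $a=1/f$. At most two terms of the sum contribute to $f(x)-f(x')$.
So, for small $c_0$, the function $a$ takes values in $[1/2,2]$ and has modulus $\omega$.

The $u_k$ converge uniformly to a Lipschitz function $u$, and $|Du_k|^2\to f$ uniformly.
Away from the origin of the plane, $u$ is smooth and $|Du|^2=f$.

\medskip
{\bf Step 2. Minimality.} Let $H(x,p)=\sqrt{a(x)}\,|p|$, so that $H(\cdot,Du)=1$ almost everywhere.
Let $V\Subset\rn$ be a domain, let $v\in W^{1,\infty}(V)\cap C(\overline V)$ equal $u$ on $\partial V$, and put $\lz=\|H(\cdot,Dv)\|_{L^\infty(V)}$. We must show that $\lz\ge1$.

Fix $x\in V$. Since $|Du_k|\ge1/2$, the gradient line of $u_k$ through $x$ reaches $\partial V$ in both directions.
Let $\gamma_k$ be its arc in $V$ through $x$, with endpoints $y_k^\pm\in\partial V$. Then
$$I_k:=\int_{\gamma_k}|Du_k|\,d\mathcal H^1=u_k(y_k^+)-u_k(y_k^-)\ge\operatorname{dist}(x,\partial V).$$
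Since $f$ is continuous and $|Dv|\le\lz\sqrt f$ almost everywhere,
$$I_k-2\|u-u_k\|_{L^\infty}\le v(y_k^+)-v(y_k^-)\le\lz\int_{\gamma_k}\sqrt f\,d\mathcal H^1=\lz(1+o(1))I_k.$$
Letting $k\to\infty$ gives $\lz\ge1$.

\medskip
{\bf Step 3. Irregularity.} We have $u(0)=0$, and $u(x)=e_k\cdot x$ near $\partial Q_k$.

Suppose that \eqref{dini} fails. Then $\sum_k\ez_k=\infty$ while $\ez_k\to0$, so every unit vector of the plane is a limit point of $\{e_k\}$.
If $u$ were differentiable at $0$, then $u(r_ke_k)=r_k$ would give $Du(0)\cdot e_k\to1$. This is impossible, and (i) follows.

Finally, $Du(s_ke_k^\perp)=e_k$. The points $s_ke_k^\perp$ and $s_{k+1}e_{k+1}^\perp$ are at distance at most $2s_k$, and $|e_{k+1}-e_k|\ge\ez_k/2$.
If $\omega(r)=r^\sigma$, then $\ez_k=c_0s_k^{\sigma/2}$, and (ii) follows.
\end{proof}

\section{Further discussion}

Corollary \ref{iff} settles the $C^1$ question in the plane. Two quantitative questions are not settled here.

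\begin{rem}\rm
For $n\ge3$ there is a gap between the exponent $\theta$ of Theorem \ref{alldim} and the exponent $1/2$ of Theorem \ref{sharp}.
The obstacle is Lemma \ref{harnack}: in higher dimensions steep curves are not ordered, so there are no extremal ones.
Theorem \ref{model} does not seem to replace this lemma, since it does not improve when the function is already flat.
\end{rem}

\begin{ques}
Does Theorem \ref{plane} hold for $n\ge3$? For $A\in C^{0,\sigma}$ with small $\sigma$, are absolute minimizers for \eqref{quad} of class $C^{1,\sigma/2}$?
\end{ques}

\end{document}
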